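# Three-arm exponent and geodesic networks of the planar Poisson line SIRSN

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Poisson line process in the plane, marked by speed limits with a power law of exponent $\gamma>2$, generates a random metric whose geodesics form a scale-invariant random spatial network (SIRSN). We prove that three disjoint geodesics cross the annulus of radii $r$ and $1$ with probability $r^{2/(\gamma-1)+o(1)}$. The points from which three disjoint geodesics start have dimension exactly $2$ for the random metric, whatever $\gamma$, and Euclidean dimension $2(\gamma-2)/(\gamma-1)$.

We deduce that the largest number of geodesics between two points is exactly nine. Both numbers, two and nine, are those of the Brownian map.

## 1. Introduction

Throw lines at random in the plane and give each a speed limit, so that slow lines are dense and fast lines are rare. The time needed to drive between two points is a random metric. Its geodesics coalesce: near a typical point they all follow the same path, and two typical points are joined by a single geodesic. The fine structure of the network lies in the exceptions. A *star* is a point from which three disjoint geodesics start. The aim of this paper is to compute how many stars there are, and how many geodesics may join two points.

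Aldous (2014) proposed the model as a natural example of a SIRSN. Kendall (2017) built the metric, and Kahn (2016) proved that its geodesics form a SIRSN. Kahn closed his article by asking how far this space resembles the Brownian map. Blanc (2022) then showed that its Hausdorff dimension is $2(\gamma-1)/(\gamma-2)$. Blanc, Curien and Kahn (2024) proved that geodesics are locally polygonal, and that the number of disjoint geodesics starting from a point is bounded by a constant, which is not explicit.

For the Brownian map, Miller and Qian (2020) and Le Gall (2022) showed that stars have dimension $2$, and the former that two points are joined by at most nine geodesics. Dauvergne (2025) obtained analogous results for the directed landscape, and conjectured that the dimension $2$ persists in Liouville quantum gravity. These proofs rest on the exact solvability of the models. The closest work to ours is that of Bhatia, Gwynne and Harper (2026). They proved by a topological argument that stars have dimension *at least* $2$ in a class of planar metrics that includes the present one.

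We prove the matching upper bound for the Poisson line metric, for every $\gamma>2$. It comes from an exact exponent (Theorem 5.3):
$$
\mathbb P\big[\text{three disjoint geodesics join }B(0,r)\text{ to }\partial B(0,1)\big]=r^{2/(\gamma-1)+o(1)} .
$$
Stars then have dimension $2$ for the random metric (Theorem 5.2). Moreover, almost surely no two points are joined by more than nine geodesics, and a dense set of pairs are joined by exactly nine (Theorem 6.4).

Intuitively, a star is determined by the two differences of its distances to three targets, so that stars are parameterized by a piece of plane. The five-arm exponent of planar percolation is found by a count of the same flavour (Kesten, Sidoravicius and Zhang, 1998). There are two obstacles here. The count breaks down when a geodesic has a competitor that is almost as fast. And since lines are infinite, a single fast line ties together many scales. We show that neither situation affects the exponent.

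Section 2 gives notation and known results. In Section 3 we prove that, away from its ends, a geodesic only uses lines that are fast enough, which provides independence between scales. Section 4 contains the main step, the upper bound on the probability of three arms. Section 5 gives the dimensions and the matching lower bound. Section 6 counts geodesics, and Section 7 lists some questions.

## 2. Notation, definitions, known results

Balls $B(x,r)$ are closed and Euclidean, and $B_k=B(0,2^{-k})$. We fix $\gamma>2$ and set
$$
h=\frac{\gamma-2}{\gamma-1},\qquad\text{so that}\qquad 2-2h=\frac2{\gamma-1}.
$$
The letters $C$ and $c$ denote positive constants that depend only on $\gamma$, unless stated otherwise.

A line is given by its direction $\vartheta\in[0,\pi)$ and its *offset* $t$, the signed distance to the origin. A *road* is a line with a speed $v$, and $1/v$ is its *slowness*. Let $\Pi$ be the Poisson process of roads with intensity $\frac12\,d\vartheta\,dt\,(\gamma-1)v^{-\gamma}dv$. Almost surely no two roads are parallel and no three are concurrent. A *crossing* is the intersection of two roads.

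The *range* of a road is $v^{\gamma-1}$, so a road of range $\rho$ has speed $\rho^{1-h}$. On average, $\pi r/\rho$ roads of range more than $\rho$ hit a ball of radius $r$. The law of $\Pi$ is invariant under isometries, and under multiplication of both lengths and ranges by $\lambda$. The latter multiplies times by $\lambda^h$.

We write $T_{xy}$ for the least time needed to drive from $x$ to $y$ within the speed limits. Geodesics are parameterized by time.

**Definition 2.1.** A point $x$ is a *star* if three nontrivial geodesics start from $x$ and are pairwise disjoint apart from $x$. The set of stars is $\Sigma$. The event $\mathcal A(r)$ is that three disjoint geodesics join $B(0,r)$ to $\partial B(0,1)$.

We collect the results we need. Property (K1) is from Kendall (2017) and Theorem 3.1 of Kahn (2016). The others are from Blanc, Curien and Kahn (2024, Theorems 1 and 2, and Section 2).

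**Theorem 2.2.** *Almost surely:*

- **(K1)** *$(\mathbb R^2,T)$ is a geodesic space with the Euclidean topology and compact closed balls. For every $h'<h$, the ratio $T_{xy}/|x-y|^{h'}$ is bounded on bounded sets.*
- **(K2)** *For any geodesic $g:[0,t]\to\mathbb R^2$ and $0<t'<t''<t$, the restriction of $g$ to $[t',t'']$ consists of finitely many segments of roads.*
- **(K3)** *This restriction is the only geodesic between its ends.*
- **(K4)** *A point lying on exactly one road is not a star. A geodesic starting from a crossing begins with a segment of one of its two roads.*
- **(K5)** *For a point $x$ fixed in advance and any $\delta>0$, there are $\eta\in(0,\delta)$ and $z\in B(x,\delta)\setminus B(x,\eta)$ such that every geodesic from $B(x,\eta)$ to the outside of $B(x,\delta)$ contains $z$.*

We shall mostly work in subnetworks.

**Definition 2.3.** A road has *level* $a\in\mathbb Z$ if its range is in $(2^{-a},2^{-a+1}]$. The network $\Pi_{j,k}$ consists of the roads with level in $(j,k]$; we allow $j=-\infty$ and $k=\infty$. A *route* of a network is a path made of finitely many segments of its roads, driven at full speed, that is fastest among such paths with the same ends. A *turn* is a point where it changes road.

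Networks with disjoint sets of levels are independent. If a piece of a route only uses roads of a smaller network, then it is a route of that network. By (K2), a geodesic deprived of neighbourhoods of its ends is a route of $\Pi$.

## 3. Routes avoid slow roads

This section gives a quantitative counterpart of (K2). Throughout, $n$ is large and $M=n^3$.

**Definition 3.1.** Let $z\in\mathbb R^2$, let $r,u>0$, and put $N=ru^{-(\gamma-1)}$. Let $I$ be an arc of directions. A *$(z,r,u)$-fence in $I$* is a pair of roads $\ell_1,\ell_2$ such that:

1. their speeds are in $[6u,12u]$, and their directions are in $I$ and differ by at most $1/N$;
2. they pass within $r/100$ of $z$, on opposite sides of $z$;
3. every other road that is faster than $u/2$ and hits $B(z,r)$ makes an angle at least $30/N$ with $\ell_2$.

Let $G_n$ be the event that the following hold.

- **(G1)** For every power of two $s\in[2^{-n},16]$, every integer $i\ge0$ and every $z\in B(0,M^2)$, each arc of length $1/20$ contains a $(z,\,2^{-i-2}s,\,2^{-i}(s/M)^{1-h})$-fence.
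- **(G2)** For every $z\in B(0,2)$ and $1\le a\le n$, at most $M^5$ roads of level $a$ pass within $M^42^{-a+1}$ of $z$.

**Lemma 3.2.** *For large $n$, $\mathbb P[G_n^c]\le e^{-n^2}$.*

*Proof.* Fix $z,r,u$ and an arc of length $1/50$. It contains $\lfloor N/5000\rfloor$ disjoint subarcs of length $100/N$. For each of them, consider the roads faster than $u/2$ that hit $B(z,2r)$ and have direction in the subarc. With probability at least $c$, independently for each subarc, all the following hold:

- there are exactly two such roads;
- their directions are in the central part of length $1/N$, and their speeds are in $[6u,12u]$;
- their offsets from $z$ are in $[r/300,r/200]$ and $[-r/200,-r/300]$.

They then form a fence for every centre within $r/1000$ of $z$. In (G1) we have $N=M2^{i(\gamma-2)-2}$. A union bound over a net of centres and finitely many arcs shows that (G1) fails with probability at most
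$$
\sum_{i\ge0}CnM^44^{n+i}\exp\big(-cM2^{i(\gamma-2)}\big).
$$
Property (G2) follows from a union bound over a net and the tail of a Poisson variable of mean $CM^4$. ∎

**Lemma 3.3.** *On $G_n$, let $j\le0$ and $M2^{-n}\le r\le8$. Two points of $B(0,4)$ that lie on roads of $\Pi_{j,n}$, at distance at most $r$, are joined in $\Pi_{j,n}$ in time at most $CMr^h$.*

*Proof.* Let $s$ run through the powers of two from $M2^{-n}$ to the first one above $r$. By (G1) with $i=0$, the network has roads of speed at least $(s/M)^{1-h}$ within $s/400$ of any relevant point, in any arc of length $1/20$.

Start from one of the two points. For each $s$ in turn, drive to such a road, nearly perpendicular to the current one. This covers a distance at most $s$ at speed at least $(s/2M)^{1-h}$, so the total time is at most $CMr^h$.

Do the same from the other point. We end on two roads of speed at least $(r/M)^{1-h}$, at points at most $Cr$ apart. A third road of the same kind, making an angle at least $\pi/8$ with both, completes the path. ∎

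**Proposition 3.4.** *On $G_n$, let $g$ be a route of $\Pi_{j,k}$, with $j\le0$. Let $z\in g\cap B(0,M^2-1)$ be at distance at least $s\in[2^{-n},1]$ from both ends of $g$. Then every segment of $g$ through $z$ is on a road of range more than $s/(2M)$.*

The idea is that a fictitious shortcut across a slow corner can be slid, at no cost, until it lies on a real road.

*Proof.* Round $s$ down to a power of two. Suppose that a segment through $z$ has speed at most $(s/M)^{1-h}$.

*Step 1: a slow corner.* Put $u_i=2^{-i}(s/M)^{1-h}$. Let $i$ be the largest integer such that a segment of $g$ of speed at most $u_i$ meets $B(z,(1-2^{-i})s)$, at a point $z_1$ say. Put $u=u_i$ and $r=2^{-i-2}s$. Then $B(z_1,2r)$ contains no end of $g$, and every segment of $g$ that meets this ball is faster than $u/2$. The fences with parameters $r,u$ belong to the network, since their speeds lie between $6u$ and $1$.

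A road from a fence nearly perpendicular to our segment crosses its line within $r/50$ of $z_1$. So either it crosses the segment there, or $g$ turns within $r/50$ of $z_1$. In both cases, after reversing $g$ if needed, we get a point $z_0\in B(z_1,r)$ with two properties:

- $g$ arrives at $z_0$ along a road $\ell$ of speed $v\le u$;
- another road $\ell'$ of the network, of speed $v'\ge v$, passes through $z_0$.

Keep only the piece of $g$ from its last visit $x$ to $\partial B(z_0,r)$ before $z_0$, to its first visit $y$ after $z_0$. Let $T$ be its time. Let $\mathcal L$ consist of the roads it uses and of $\ell'$. These are all faster than $u/2$ and hit $B(z_0,r)$.

Two nearly perpendicular fence roads cross near $z_0$. The roads through $x$ and $y$ each meet one of them within distance $Cr$. Hence $T\le Cr/u$.

*Step 2: a fictitious shortcut.* Let $\beta\in(0,\pi/2]$ be the angle between $\ell$ and $\ell'$. Let $P$ be a point of $g$ just before $z_0$. For $\varphi\in(0,\pi/8)$, choose $Q\in\ell'$ so that the triangle $Pz_0Q$ has angle $\beta$ at $z_0$ and angle $\varphi$ at $P$. By the law of sines,
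$$
|Pz_0|-|Qz_0|=|PQ|\,\frac{\cos(\varphi+\beta/2)}{\cos(\beta/2)}>\frac{|PQ|}3,
$$
and therefore
$$
\frac{|PQ|}{3u}+\frac{|Qz_0|}{v'}<\frac{|Pz_0|}{v}. \tag{3.1}
$$

The directions of $PQ$ fill an arc of length $\pi/8$. It contains an arc $I$ of length $1/20$ whose directions make an angle at least $1/20$ with both $z_0x$ and $z_0y$. Take a $(z_0,r,u)$-fence $(\ell_1,\ell_2)$ in $I$. Let $H_1,H_2$ be the closed half-planes bounded by $\ell_1,\ell_2$ that contain $z_0$, and let $W=H_1\cap H_2$. Each of $x$ and $y$ is at distance at least $r/30$ from $H_1$ or from $H_2$.

Let $T_{\mathcal L}$ be the travel time on $\mathcal L$. Consider the pairs of points $P,Q$ on roads of $\mathcal L$ such that $P\in W$ and $Q-P$ is parallel to $\ell_1$. Put
$$
J(P,Q)=T_{\mathcal L}(x,P)+\frac{|PQ|}{3u}+T_{\mathcal L}(Q,y).
$$
This function is continuous and tends to infinity at infinity. By (3.1), its minimum is less than $T$. Choose a minimizer with $P$ as close as possible to $\ell_1$. Since $g$ is a route, $P\ne Q$.

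*Step 3: the shortcut is real.* If $P\in\ell_1$, we drive from $P$ to $Q$ on $\ell_1$ and beat $g$.

If $P\in\ell_2\setminus\ell_1$, a road of $\mathcal L$ through $Q$ is neither $\ell_1$ nor $\ell_2$. By the definition of a fence, it meets $\ell_2$ at a point $Q'$ with $|QQ'|\le|PQ|/20$. Driving from $P$ to $Q$ via $Q'$ takes time at most
$$
\frac{21}{20}\frac{|PQ|}{6u}+\frac1{20}\frac{2|PQ|}{u}<\frac{|PQ|}{3u},
$$
and we beat $g$ again.

So $P$ is interior to $W$, and in particular $P\neq x$. Also $Q\ne y$. Otherwise $y\in H_1$, so $y$ is at distance at least $r/30$ from $H_2$. Then $|PQ|\ge Nr/30$ and $J>T$, since $N$ is large.

Thus a fastest path from $x$ to $P$ ends with a segment, and a fastest path from $Q$ to $y$ begins with one. Neither segment is parallel to $\ell_1$. Translate the line $PQ$ slightly, and let $P$ and $Q$ slide along the roads of these segments. The total time is an affine function of the displacement, so by minimality it is constant. This gives a minimizer closer to $\ell_1$, a contradiction. ∎

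## 4. Three arms are rare

**Theorem 4.1.** *As $r\to0$, we have $\mathbb P[\mathcal A(r)]\le r^{2-2h+o(1)}$.*

The strategy is as follows.

- We define an exponent $\xi_*$ for three arms in the networks $\Pi_{j,k}$.
- We show that a fast road near the centre forces a second one. Such configurations are too costly to contribute to $\xi_*$.
- Arms with no close competitor are called stable. Planarity shows that they have exponent at least $2-2h$, up to a small error.
- Unstable arms produce a near-tie, which has an extra polynomial cost. So they do not contribute to $\xi_*$ either.

### 4.1. Cutting the arms

For integers $0\le j\le k$ and $b\ge0$, let $A_{j,k}(b)$ be the event that three disjoint routes of $\Pi_{j,k}$ cross the annulus with centre $0$ and radii $2^{-k+b}$ and $2^{-j-b}$. If $2b\ge k-j$, it is the sure event. This event depends only on $\Pi_{j,k}$ and increases with $b$. By scaling, its probability may be written $p(k-j,b)$.

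Say that $\xi$ is *admissible* if there is $C_\xi$ such that
$$
p(m,b)\le C_\xi\,2^{C_\xi b-\xi m}\qquad\text{for all }m,b .
$$
Let $\xi_*$ be the supremum of the admissible numbers in $[0,2-2h]$. For any sequence $b=o(n)$,
$$
p(m,b)\le2^{-\xi_*m+o(n)}\qquad\text{uniformly in }m\le n. \tag{4.1}
$$

**Proposition 4.2.** $\xi_*=2-2h$.

We use the intermediate scales $t_1=\lceil n^{1/4}\rceil$, $t_2=\lceil n^{1/2}\rceil$ and $t_3=\lceil n^{3/4}\rceil$. We fix integers $b=b(n)$ with $t_3\le b=o(n)$, and put $r=2^{-n+b}$ and $R_0=2^{-b}$. The terms $o(n)$ below are deterministic and uniform in all indices.

The network is $\Pi_{0,n}$. For the last step of the proof, Lemmas 4.3 to 4.5 also allow $\Pi_{-\infty,n}$. *Arms* are three disjoint routes of the network that cross the annulus of radii $r$ and $R_0$, and meet its boundary only at their ends.

**Lemma 4.3.** *Suppose that $G_n$ holds and there are arms.*

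1. *At a point $z$ with $2r\le|z|\le R_0/2$, the arms only use roads of range more than $|z|/(4M)$. If the network is $\Pi_{0,n}$, then $A_{0,j}(2b)$ holds for all $j\le n$.*
2. *If $L\ge b$ and no road of the network with level at most $k$ hits $B_{k+L}$, then $A_{k,n}(L)$ holds.*

*Proof.* The bound on the range is Proposition 3.4 with $s=|z|/2$. In both items, the relevant pieces of the arms only use roads of the smaller network. ∎

### 4.2. Fast roads near the centre

The *stretch* of a road of the network is the interval of integers
$$
I(\ell)=\{k\in[1,n]:\ k\ge\text{level}(\ell)\text{ and }\ell\text{ hits }B_k\}.
$$
These are the scales at which $\ell$ is abnormally fast. The mean number of stretches that start at a given integer and have length at least $t$ is at most $2\pi2^{-t}$.

Let $S_{j,k}$ be the total length of the stretches that start in $(j,k]$ and have length at least $t_1$. With $\theta=1-h/2$, the exponential formula for Poisson processes gives
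$$
\mathbb E\big[2^{\theta S_{j,k}}\big]\le\exp\Big(2\pi n\sum_{t\ge t_1}2^{-(1-\theta)t}\Big)\le2. \tag{4.2}
$$

**Lemma 4.4.** *Suppose that $G_n$ holds and there are arms. Let $b+t_2\le m\le n-b-t_2$, and let $\ell$ be a road whose stretch contains $[m-t_2,m+t_2]$. Then the stretch of another road contains $[m-t_1,m]$ or $[m+Ct_1,m+ct_2]$.*

*Proof.* Take $2^{-m}$ as the unit of length and $2^{-hm}$ as the unit of time. Put $K=2^{t_1}$ and $\varepsilon=2^{-\min(h,1-h)t_2}$. Write $X\lesssim Y$ for $X\le K^CY$. Note that $M\lesssim1$, and that $K^C\varepsilon\to0$ for any $C$.

Assume that the first alternative fails. Then all other roads hitting the unit ball have speed at most $K$. The road $\ell$ has speed at least $1/\varepsilon$ and passes within $2^{-t_2}$ of the origin.

Keep from each arm a piece inside the unit ball that goes from radius $2^{-t_2}$ to radius $1$. By Lemma 3.3, any $p\in\ell$ can be reached from the start of this piece in time $\lesssim\varepsilon(1+|p|)$.

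As $\ell$ is the fastest road in the ball, each piece meets $\ell$ in a segment, possibly empty. This segment begins at a time $\lesssim\varepsilon$, hence inside a ball $B(0,d)$ with $\varepsilon\le d\lesssim\varepsilon$. Two disjoint pieces cannot leave $B(0,d)$ along $\ell$ in the same direction. So for one of the three pieces, the segment is contained in $B(0,d)$.

Let $g$ be the part of this piece after the segment, or the whole piece if the segment is empty. It stays on one side of $\ell$, has speed at most $K$, and lasts at least $t_0=1/(2K)$. Moreover $|g(0)|\lesssim\varepsilon$, and any $p\in\ell$ can be reached from $g(0)$ in time $\lesssim\varepsilon(1+|p|)$.

Let $y(t)$ be the distance from $g(t)$ to $\ell$. Compare $g$ with a path through the projection of $g(t_0)$ on $\ell$. Lemma 3.3 gives
$$
t_0\le K^C\varepsilon+CM\max\big(y(t_0),2^{-t_2}\big)^h ,
$$
so that $y(t_0)\gtrsim1$. Hence the largest slope $\nu$ of $y$ on $[0,t_0]$ satisfies $\nu\gtrsim1$.

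Let $t^*\le t_0$ be a time inside a segment with slope $\nu$. The road of this segment meets $\ell$ at a point $p$ with $|p|\lesssim1$. Driving on it from $p$ to $g(t^*)$ takes time $y(t^*)/\nu$. Since $g$ is a route, $t^*\le K^C\varepsilon+y(t^*)/\nu$. Therefore
$$
\int_0^{t^*}\big(\nu-y'(t)\big)\,dt\lesssim\varepsilon .
$$
The integrand is nonnegative, and $y'(t^*)=\nu$. So $y'\ge\nu/2$ at some time $\lesssim\varepsilon$. The road used at that time is not $\ell$, has speed $\gtrsim1$, and passes at distance $\lesssim\varepsilon$ from the origin. This is the second alternative. ∎

Call a stretch *long* if it has length at least $t_3$. A *cluster* is a maximal interval of integers $(j,k]$ covered by long stretches.

**Lemma 4.5.** *Suppose that $G_n$ holds and there are arms. For every cluster $(j,k]$, we have $S_{j,k}\ge2(k-j)-o(n)$, and $A_{k,n}(b)$ holds.*

*Proof.* We may assume that $k+b\le n$ for the second claim. A road of level at most $k$ hitting $B_{k+b}$ would have a long stretch containing $k+1$. So there is no such road, and Lemma 4.3 applies.

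For the first claim we may assume that $S_{j,k}\le2n$. The cluster then contains at most $2n/t_3$ long stretches. Discard the integers of the cluster that are within $b+2t_3$ of its ends, or within $t_2$ of an end of a long stretch. This removes $o(n)$ integers.

Each remaining $m$ lies in a long stretch, and Lemma 4.4 provides a second stretch. The latter has length at least $t_1$ and starts no later than $k$. It starts after $j$, since otherwise it would be long and contain $j$. So both stretches are counted in $S_{j,k}$.

Now extend by $Ct_1$ to the left each of these stretches whose length is at least $ct_2/2$. This adds $O(nt_1/t_2)=o(n)$ to the total length. After that, every remaining $m$ is covered twice. ∎

From now on the network is $\Pi_{0,n}$, and $D$ is the travel time in it.

**Lemma 4.6.** *For every $\epsilon>0$,*
$$
\mathbb P\big[A_{0,n}(b)\text{ and some stretch has length}\ge\epsilon n\big]\le2^{-(\xi_*+h\epsilon)n+o(n)}.
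$$

*Proof.* On this event and $G_n$, there is a cluster $(j,k]$ with $k-j\ge\epsilon n$. The events $A_{0,j}(2b)$, $\{S_{j,k}\ge2(k-j)-o(n)\}$ and $A_{k,n}(b)$ then hold. They depend on $\Pi_{0,j}$, $\Pi_{j,k}$ and $\Pi_{k,n}$ respectively, so they are independent. By (4.1) and (4.2), their intersection has probability at most
$$
2^{-\xi_*(n-k+j)-(2-h)(k-j)+o(n)} .
$$
Since $2-h\ge\xi_*+h$, we conclude by summing over $j$ and $k$. ∎

### 4.3. Stable arms

Fix $\delta\in(0,1/4)$. Put $m_1=\lfloor(1-2\delta)n\rfloor$ and $R=2^{-m_1}$. Let $\tau=CMr^h$ be the bound that Lemma 3.3 gives for the time between two points of the network in a ball of radius $r$.

Consider three disjoint routes $g_i$, from $x_i\in\partial B(x,r)$ to $y_i\in\partial B(x,R_0/2)$, that meet $B(x,r)$ only at $x_i$. Let $u_i$ be the first point of $g_i$ on $\partial B(x,R)$. The triple is *stable* if
$$
D(x_i,u_i)+D(u_i,y_j)>D(x_j,y_j)+10\tau\qquad\text{for all }i\ne j. \tag{4.3}
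$$
The point $x$ is *stable* if it has a stable triple.

**Lemma 4.7.** $\mathbb P[0\text{ is stable}]\le2^{-(2-2h-4\delta)n+o(n)}$.

*Proof.* We work on $G_n$ and count the stable points of $r\mathbb Z^2\cap B(0,R_0/16)$. For each of them, choose a stable triple and stop its routes when they first hit $\partial B(0,R_0/4)$. We still call the ends $y_i$. By the triangle inequality, (4.3) is preserved.

By Proposition 3.4, the new ends are on roads of range more than $R_0/(16M)$. By (G2), they belong to a set of at most $2nM^5$ points that does not depend on $x$.

Put $\phi_i=D(x_i,y_i)$, which is at most $CM$. The *type* of $x$ consists of $(y_1,y_2,y_3)$ and of the square of the grid $\tau\mathbb Z^2$ that contains $(\phi_1-\phi_3,\phi_2-\phi_3)$. There are at most $2^{2hn+o(n)}$ types.

For $i\ne j$ and $w$ in the network, put $\psi_{ij}(w)=D(w,y_j)-D(w,y_i)$. By (4.3) and the triangle inequality,
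$$
\begin{aligned}
\psi_{ij}(w)&>\phi_j-\phi_i+10\tau&&\text{if }w\in g_i\setminus B(x,R),\\
\psi_{ij}(w)&\le\phi_j-\phi_i+2\tau&&\text{if }w\in g_j\cup B(x,r).
\end{aligned}
$$

Let $x$ and $x'$ have the same type, with $|x-x'|>2R$. Their values of $\phi_j-\phi_i$ differ by at most $2\tau$. So $g_i\setminus B(x,R)$ misses $g'_j\cup B(x',r)$ for $j\ne i$, and symmetrically. As $B(x,R)$ and $B(x',R)$ are disjoint, $g_i$ misses both $g_j'$ and $B(x',r)$.

Suppose that three points of the same type are pairwise more than $2R$ apart. For each $i$, the union of their three routes to $y_i$ is connected. These three unions are disjoint. Each of them touches each of the three balls of radius $r$, at exactly one point. This draws $K_{3,3}$ as a minor in the plane, which is impossible.

Hence the points of a given type lie in two balls of radius $2R$, and there are at most $C(R/r)^2\le C2^{4\delta n}$ of them. So at most $2^{(2h+4\delta)n+o(n)}$ of the $2^{2n-o(n)}$ grid points are stable. We conclude by translation invariance and Lemma 3.2. ∎

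### 4.4. Near-ties

We need a bound on parametric shortest paths. It goes back to Gusfield (1980) for one parameter; see Barth, Funke and Proissl (2022) for several. We include the short proof.

**Lemma 4.8.** *Consider a simple graph with $V\ge2$ vertices. Suppose that its edge weights are affine functions of a parameter in $\mathbb R^2$, and are positive on a set $\Omega$. Then $\Omega$ can be split into $V^{C\log V}$ parts, on each of which every finite distance is affine.*

*Proof.* Let $d_k(a,a')$ be the least weight of a walk with at most $2^k$ edges. Then $d_{k+1}(a,a')=\min_z\,(d_k(a,z)+d_k(z,a'))$. Consider a part on which all finite $d_k$ are affine. There, the minimizers are decided by the signs of at most $V^4$ affine functions, which take at most $CV^8$ sign patterns. Iterate $\lceil\log_2V\rceil$ times. ∎

**Lemma 4.9.** *Let $L=L(n)$ be integers with $2b\le L=o(n)$. Let $U$ be the event that $G_n$ and $A_{0,n}(b)$ hold, no stretch is longer than $L$, and $0$ is not stable. Then*
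$$
\mathbb P[U]\le2^{-(\xi_*+h\delta/2)n+o(n)}.
$$

*Proof.* Put $m=\lfloor(1-\delta)n\rfloor$. On $U$, a road of the network that hits $B_k$, with $k\le n$, has level more than $k-L$. By Lemma 4.3, the events
$$
A_{0,m-3L}(2b)\qquad\text{and}\qquad A_{m+L,n}(L) \tag{4.4}
$$
hold. Stop the arms at radius $R_0/2$, and choose $i\ne j$ for which (4.3) fails. Let $\eta$ be a route from $u_i$ to $y_j$. The *competitor* is the path that follows $g_i$ up to $u_i$ and then $\eta$.

*Step 1: a turn that the competitor avoids.* Let $q$ be the first turn of $g_j$ after its last visit to $B_m$. The road along which $g_j$ leaves $B_m$ has level more than $m-L$. By Lemma 4.3, it is too slow to be used at radius $2^{-m+2L}$. So $2^{-m}\le|q|\le2^{-m+2L}$. For the same reasons, the roads $\ell$ and $\ell'$ used just before and just after $q$ have levels in $(m-3L,m+L]$.

The arm $g_i$ avoids $q$. If $\eta$ contained $q$, the failure of (4.3) and Lemma 3.3 would give
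$$
D(x_i,u_i)\le D(x_j,q)+10\tau\le2^{-hm+o(n)} .
$$
But speeds in $B(0,R)$ are at most $(2^LR)^{1-h}$, so $D(x_i,u_i)\ge2^{-hm_1-o(n)}$. This is a contradiction, so the competitor avoids $q$.

*Step 2: a small graph.* Put $\omega=\Pi_{0,n}\setminus\{\ell,\ell'\}$. It still satisfies (G2). Let $\Gamma(\omega)$ be the set of points where a circle $\partial B_k$, with $k\in\{n-b,\,m_1,\,b+1\}$, meets a road of $\omega$ of level at most $k+L$. By (G2), this set has $2^{o(n)}$ points.

The points $x_i$ and $x_j$ are on roads of level more than $n-b-L$. By Lemma 4.3, $u_i$ and $y_j$ are on roads of level at most $m_1+L$ and $b+1+L$ respectively. None of these roads is $\ell$ or $\ell'$. So the four points are in $\Gamma(\omega)$.

Let $\mathcal N$ be the set of roads of $\omega$ whose distance to one of the four points is at most $M^4$ times their range. By (G2), $|\mathcal N|\le4nM^5$. The route $g_j$ and the two halves of the competitor last at most $CM$, at speed at most $1$. By Proposition 3.4, they only use roads of $\mathcal N\cup\{\ell,\ell'\}$.

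Form the graph whose vertices are the four points and the crossings of these roads, with travel times as edge weights. Let $d$ be the distance in this graph with $q$ removed. Let $q^-\in\ell$ and $q^+\in\ell'$ be the neighbours of $q$ along $g_j$. Put
$$
f_1=d(x_j,q^-)+\text{time}(q^-q)+\text{time}(qq^+)+d(q^+,y_j),\qquad f_0=d(x_i,y_j).
$$
Then $f_1=D(x_j,y_j)$. Step 1 gives $f_0\le f_1+10\tau$, and the triangle inequality gives $f_0\ge f_1-\tau$. So
$$
|f_1-f_0|\le10\tau. \tag{4.5}
$$

*Step 3: (4.5) is unlikely.* Fix a configuration $\omega$ satisfying (G2), and four points of $\Gamma(\omega)$. Consider all pairs of roads $(\ell,\ell')$ that hit $B_{m-2L}$ and have levels in $(m-3L,m+L]$. We bound the intensity measure of the pairs for which (4.5) holds, for one of the four choices of $q^\pm$.

Take $2^{-m}$ as the unit of length and $2^{-hm}$ as the unit of time. Then $10\tau$ becomes $s=2^{-h\delta n+o(n)}$. Offsets and slownesses are bounded by some $\Lambda=2^{O(L)}$, and the density of the intensity in these coordinates is at most $2^{O(L)}$.

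Fix generic values of all coordinates except the offset $t$ of $\ell$ and the slowness $\sigma$ of $\ell'$. The graph has at most $n^C$ vertices, and it changes at no more than $n^C$ values of $t$. Between those values, all edge weights are affine in $(t,\sigma)$, except for the two edges of $\ell'$ at $q$.

The weight of $qq^+$ is $\sigma(\kappa t+\kappa')$, where $1/|\kappa|$ is the sine of the angle between $\ell$ and $\ell'$. By Lemma 4.8, $f_1-f_0$ is therefore given by one of $2^{O(\log^2n)}$ formulas
$$
\kappa t\sigma+a_1t+a_2\sigma+a_3,\qquad|\kappa|\ge1 .
$$
The $t$ with $|\kappa t+a_2|\le\sqrt s$ have measure at most $2\sqrt s$. For any other $t$, the formula lies in $[-s,s]$ for a set of $\sigma$ of measure at most $2\sqrt s$. So each formula contributes an area at most $8\Lambda\sqrt s$.

Integrate over the other coordinates, and sum over the four points. The total measure is at most $2^{-h\delta n/2+o(n)}$, uniformly in $\omega$.

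*Step 4: conclusion.* We bound $\mathbb P[U]$ by the expected number of pairs $(\ell,\ell')$ for which (4.4) and (4.5) hold, and $\omega$ satisfies (G2). The two events (4.4) are independent, and do not depend on roads with level in $(m-3L,m+L]$. The Slivnyak–Mecke formula (Last and Penrose, 2018, Theorem 4.4) gives
$$
\mathbb P[U]\le2^{-h\delta n/2+o(n)}\,p(m-3L,2b)\,p(n-m-L,L),
$$
and (4.1) completes the proof. ∎

### 4.5. End of the proof

*Proof of Proposition 4.2.* Suppose that $\xi_*<2-2h$. For each large integer $k$, the number $\xi_*+1/k$ is not admissible. So there are $n$ and $b$ with $p(n,b)>k2^{kb-(\xi_*+1/k)n}$. Since $p\le1$, we have $n\to\infty$ and $b\le3n/k$. Increasing $b$ to $t_3$ if needed, we obtain a sequence along which $t_3\le b=o(n)$ and
$$
p(n,b)\ge2^{-\xi_*n-o(n)}. \tag{4.6}
$$

By Lemma 4.6, for each fixed $\epsilon$, stretches of length at least $\epsilon n$ account for a vanishing fraction of $p(n,b)$. By a diagonal argument, we can choose $L=o(n)$, with $L\ge2b$, such that stretches longer than $L$ account for at most half of $p(n,b)$. Lemmas 3.2, 4.7 and 4.9 then give
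$$
\tfrac12\,p(n,b)\le e^{-n^2}+2^{-(2-2h-4\delta)n+o(n)}+2^{-(\xi_*+h\delta/2)n+o(n)} .
$$
For $4\delta<2-2h-\xi_*$, this contradicts (4.6). ∎

*Proof of Theorem 4.1.* Take $b=t_3$ and $r=2^{-n+b}$. By monotonicity it is enough to bound $\mathbb P[\mathcal A(r/4)]$. On $\mathcal A(r/4)\cap G_n$, property (K2) gives three disjoint routes of $\Pi$ from radius $r/2$ to radius $1/2$. By Proposition 3.4, they only use levels at most $n$ between the radii $r$ and $R_0$. So $\Pi_{-\infty,n}$ has arms.

Let $(0,k]$ be the cluster that contains $1$, with $k=0$ if there is none. Then $S_{0,k}\ge2k-o(n)$ and $A_{k,n}(b)$ holds. This is Lemma 4.5 if $k\ge1$. If $k=0$, no road of level at most $0$ hits $B_b$, and Lemma 4.3 applies.

These two events are independent. By (4.1), (4.2) and Proposition 4.2,
$$
\mathbb P[\mathcal A(r/4)]\le e^{-n^2}+\sum_{k=0}^n2^{-(2-h)k-(2-2h)(n-k)+o(n)}\le2^{-(2-2h)n+o(n)}.\qquad∎
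$$

## 5. Stars have dimension two

We use the following form of Sperner's lemma twice.

**Lemma 5.1.** *Let $\Delta$ be a triangle with sides $E_1,E_2,E_3$. Let $F_1,F_2,F_3$ be continuous nonnegative functions on $\Delta$, with $F_i=0$ on $E_i$ and with no common zero on $\partial\Delta$. Then the image of the interior of $\Delta$ under $\Phi=(F_1-F_3,F_2-F_3)$ contains a neighbourhood of $0$.*

*Proof.* Interpolate linearly between the $F_i$ and the barycentric coordinates. At any boundary point, one of the three interpolated values is zero, but not all three. So the associated maps $\Phi$ never vanish on $\partial\Delta$. For the barycentric coordinates, $\Phi$ is an affine bijection that vanishes inside $\Delta$. Hence the original $\Phi$ has degree $\pm1$ around $0$. ∎

**Theorem 5.2.** *Almost surely, the set $\Sigma$ of stars has Hausdorff dimension $2$ for the metric $T$, and $2(\gamma-2)/(\gamma-1)$ for the Euclidean metric. Moreover, $\Sigma$ is a countable union of sets whose upper box dimension for $T$ is at most $2$.*

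*Proof.* Let $\Sigma_k$ be the set of stars in $B(0,k)$ whose three geodesics can be chosen to reach Euclidean distance $1/k$. Let $N_k(r)$ be the number of balls $B(x,r)$, with $x\in r\mathbb Z^2$, that meet $\Sigma_k$. By invariance, for small $r$,
$$
\mathbb E[N_k(r)]\le Ck^2r^{-2}\,\mathbb P[\mathcal A(4kr)]. \tag{5.1}
$$
By Theorem 4.1 and the Borel–Cantelli lemma, $\Sigma_k$ has Euclidean upper box dimension at most $2h$. By (K1), its upper box dimension for $T$ is at most $2$.

The lower bound for $T$ is due to Bhatia, Gwynne and Harper (2026). Here is a short version of their argument, using (K2). Fix a deterministic triangle, and let $F_i(x)$ be the time from $x$ to its side $E_i$. By Lemma 5.1, the image of the interior of the triangle under $\Phi$ has positive area.

From an interior point $x$, draw a fastest path to each side. Suppose that those to $E_i$ and $E_j$ meet outside $x$, and let $w$ be their last common point. By (K2), $w$ is a crossing, or the intersection of a road with a side, or a corner of the triangle. There are countably many such points, and
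$$
F_i(x)-F_j(x)=F_i(w)-F_j(w).
$$
So $x$ is a star as soon as $\Phi(x)$ avoids a countable union of lines. Thus $\Phi(\Sigma)$ has positive area. Since $\Phi$ is Lipschitz for $T$, the dimension of $\Sigma$ for $T$ is at least $2$. By (K1), its Euclidean dimension is at least $2h$. ∎

**Theorem 5.3.** *For every $\gamma>2$, as $r\to0$,*
$$
\mathbb P[\mathcal A(r)]=r^{2/(\gamma-1)+o(1)} .
$$

*Proof.* Only the lower bound remains. Let $\epsilon>0$. For some $k$, the set $\Sigma_k$ has Euclidean Hausdorff dimension more than $2h-\epsilon$ with positive probability. On that event, $N_k(r)\ge r^{-2h+\epsilon}$ for all small $r$. So $\liminf_{r\to0} r^{2h-\epsilon}\,\mathbb E[N_k(r)]>0$, and we conclude with (5.1). ∎

## 6. Nine geodesics

Consider a finite family of geodesics from $x$ to $y$. Two of them can only meet at equal times. By (K3), the interior times at which they agree form an interval. So near $x$, they either coincide or are disjoint apart from $x$. The classes of geodesics that coincide near $x$ are the *germs* at $x$, and similarly at $y$.

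By (K3), a geodesic is determined by its two germs. The family is thus the edge set of a simple bipartite graph on the germs, which we call the *germ graph*.

As in Miller and Qian (2020) and Dauvergne (2025), we compare the dimension of the possible endpoints with the number of ties they must satisfy. The ties are made independent by the mechanism of Lemma 4.9: at a turn from $\ell$ to $\ell'$, the length driven on $\ell'$ depends on the offset of $\ell$.

**Lemma 6.1.** *Almost surely, any two crossings are joined by a unique geodesic.*

*Proof.* By (K2) and (K4), such geodesics have finitely many segments. Two distinct ones would contain two paths of equal time between two crossings, which together form a simple closed polygon. This polygon has a corner $\ell\cap\ell'$ other than those two crossings.

Fix the sequences of roads and the directions of travel. The difference of the two times is then $\kappa t\sigma$ plus an affine function of $(t,\sigma)$. Here $t$ is the offset of $\ell$, $\sigma$ is the slowness of $\ell'$, and $\kappa\ne0$. So the difference vanishes on a null set. We conclude with the Slivnyak–Mecke formula and a countable union. ∎

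**Lemma 6.2.** *Almost surely, there is no finite family of geodesics from a point $x$ to a point $y$ of either of the following kinds.*

1. *Both $x$ and $y$ are stars lying on no road, and the germ graph contains a forest with six edges.*
2. *The point $x$ is a crossing, $y$ lies on no road, and there are four germs at $y$.*

*Proof.* In the first case, keep only the six geodesics of the forest. Root each tree, and assign to each edge its end farther from the root. In the second case, keep one geodesic in each of the four germs at $y$, and assign that germ to it. In both cases, the incidence matrix between the kept geodesics and the assigned germs is invertible, since it is triangular with unit diagonal in a suitable order.

*Marked roads.* Turns accumulate at an endpoint that lies on no road, and nowhere else. Each road stays away from such an endpoint, so it carries finitely many turns. We can therefore choose successively a turn $q_a=\ell_a\cap\ell_a'$ in each assigned germ $a$, so close to the endpoint that:

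- the geodesics in $a$ all make this turn, and the others avoid $q_a$;
- the roads $\ell_a,\ell_a'$ are all distinct, and none contains $x$ or $y$;
- no kept geodesic turns at $\ell_a\cap\ell'_{a'}$ with $a\ne a'$.

Call these roads *marked*. Let $\Pi^-$ be $\Pi$ without them, and let $T^-$ be its metric.

In each germ $a$ at an endpoint on no road, choose a crossing $w_a$ so close to the endpoint that the piece between them meets no marked road. In the second case, set $w_a=x$ for the germs at $x$. For a kept geodesic $e$, with germs $a$ at $x$ and $a'$ at $y$, let $\theta_e$ be its time between $w_a$ and $w_{a'}$.

*The vector $\theta$ lies in a null set.* Geodesics that meet no marked road remain geodesics of $\Pi^-$. So the endpoints on no road are stars of $\Pi^-$, and
$$
\theta_e=T_{xy}-T^-_{xw_a}-T^-_{yw_{a'}} .
$$
Let $Z$ be the set of all vectors given by this formula when $T_{xy}$ is replaced by any real number, and each endpoint on no road by any star of $\Pi^-$. This set depends only on $\Pi^-$, the points $w_a$ and the germ graph.

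Whenever $\Pi^-$ satisfies the conclusion of Theorem 5.2, $Z$ has dimension at most $1+2+2=5$ in $\mathbb R^6$ in the first case. In the second case it has dimension at most $1+2=3$ in $\mathbb R^4$. So $Z$ is Lebesgue-null.

*The vector $\theta$ avoids null sets.* Apply the Slivnyak–Mecke formula to the marked roads. Then $\Pi^-$ has the law of $\Pi$, and we integrate over the marked roads. Given $\Pi^-$, there are countably many choices for the germ graph, the points $w_a$, and the finite sequences of roads and directions of travel that define the $\theta_e$. Fix one choice.

The vector $\theta$ is an affine function of the slownesses of the roads $\ell_a'$. The entry $(e,a)$ of its matrix is the length that $e$ drives on $\ell'_a$. Let $t_a$ be the offset of $\ell_a$. By the choice of the turns, this entry is
$$
\kappa_at_a\mathbf 1_{\{e\text{ has germ }a\}}+\text{a term independent of all the }t_{a'},\qquad\kappa_a\ne0 .
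$$
The determinant is a polynomial in the $t_a$. Its coefficient of $\prod_at_a$ is $\prod_a\kappa_a$ times the determinant of the incidence matrix, so it is not zero.

For almost all offsets, $\theta$ is therefore an invertible affine function of the slownesses. Hence $\theta\in Z$ only on a null set of marked roads. ∎

**Lemma 6.3.** *Almost surely, every nonempty open set contains a triangle $\Delta$ with the following property. For every $z\notin\Delta$, some point of $\Delta$ is joined to $z$ by three distinct geodesics.*

*Proof.* Say that a triangle is *good* if its angles are at least $\pi/4$, its sides lie on roads of speed at least some $V$, and all other roads that meet it have speed at most $V/10$.

The probability that $B(x_0,r)$ contains a good triangle is positive and does not depend on $r$. The event that this holds for all $r$ depends only on the roads that hit an arbitrarily small ball around $x_0$. By Kolmogorov's zero–one law, it has probability one. So every nonempty open set contains a good triangle $\Delta$.

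Let $C_i$ be the set of $x\in\Delta$ for which some geodesic from $x$ to $z$ first hits $\partial\Delta$ on the side $E_i$. These three sets cover $\Delta$, and $E_i\subset C_i$. No boundary point is in all three.

Each $C_i$ is closed. Indeed, by (K1), a convergent sequence in $C_i$ yields a limiting geodesic that reaches $E_i$ at some time $t$, and has Euclidean speed at most $V/10$ until then. Two boundary points $w,w'$ satisfy $T_{ww'}\le3|w-w'|/V$. So this geodesic cannot hit $\partial\Delta$ before time $t$.

Apply Lemma 5.1 to the Euclidean distances to the $C_i$. It gives an interior point $x\in C_1\cap C_2\cap C_3$. A geodesic from $x$ cannot first hit $\partial\Delta$ at a corner: by (K2) it would arrive along a third road through that corner. So the three geodesics are distinct. ∎

We can now state the main result of this section.

**Theorem 6.4.** *For every $\gamma>2$, almost surely any two points are joined by at most nine geodesics. The pairs joined by exactly nine are dense in $\mathbb R^2\times\mathbb R^2$.*

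*Proof.* Note that every geodesic contains crossings arbitrarily close to its ends, since crossings are dense on each road.

We first show that at most three geodesics join a crossing $x$ to any point $y$. By Lemma 6.1, they have distinct germs at $y$. If there were four, $y$ would be a star. It is not a crossing, by Lemma 6.1, so by (K4) it lies on no road. This contradicts Lemma 6.2.

Now take any finite family of geodesics between two points. The geodesics in a given germ coincide up to some crossing, so each germ contains at most three of them. If one endpoint has at most two germs, the family has at most six members.

Otherwise both endpoints are stars. If one of them is a crossing, the family has at most three members. If not, both lie on no road, by (K4). By Lemma 6.2, a spanning forest of the germ graph then has at most five edges.

A bipartite component whose spanning tree has $s\le5$ edges has at most $\lfloor(s+1)^2/4\rfloor\le9s/5$ edges. So the family has at most nine members.

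For the second claim we glue two triples at a cut point, as Angel, Kolesnik and Miermont (2017) and Gwynne (2021) do in other models. Take distinct rational points $x_0,y_0$ and $\delta<|x_0-y_0|/2$. Let $\eta$ and $z$ be given by (K5) at $x_0$.

By Lemma 6.3, there are $x\in B(x_0,\eta)$ and $y\in B(y_0,\delta)$ that are each joined to $z$ by three geodesics. By (K5), $T_{xy}=T_{xz}+T_{zy}$. So the nine concatenations are geodesics from $x$ to $y$. ∎

## 7. Conclusion

The dimension of the planar Poisson line metric takes every value above $2$ as $\gamma$ varies. Yet the dimension of its stars and the largest number of geodesics between two points do not depend on $\gamma$, and agree with those of the Brownian map. For $\gamma=3$, where the two spaces also have the same dimension, the three-arm exponent is $1$.

Several questions remain. Our argument does not quantify the $o(1)$ in Theorem 5.3. Is $\mathbb P[\mathcal A(r)]$ comparable to $r^{2/(\gamma-1)}$? The count of Lemma 4.7 is specific to three arms, and the exponents for two and for four arms are unknown to us.

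Lemma 6.2 also shows that at most five pairwise disjoint geodesics join two points. Whether four or five can occur may well depend on $\gamma$.

Finally, planarity is used throughout: to slide shortcuts, to make a third arm pay for a fast road, and to exclude $K_{3,3}$. We do not know whether any arm exponent can be computed in dimension three or more.

## References

Aldous, D. (2014). Scale-invariant random spatial networks. *Electron. J. Probab.* **19**.

Angel, O., Kolesnik, B. and Miermont, G. (2017). Stability of geodesics in the Brownian map. *Ann. Probab.* **45** 3451–3479.

Barth, F., Funke, S. and Proissl, C. (2022). An upper bound on the number of extreme shortest paths in arbitrary dimensions. In *Proc. 30th European Symposium on Algorithms*.

Bhatia, M., Gwynne, E. and Harper, B. (2026). Dimension lower bounds in random geometry via Lipschitz functions. arXiv:2606.10496.

Blanc, G. (2022). Fractal properties of Aldous–Kendall random metric. arXiv:2207.03349.

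Blanc, G., Curien, N. and Kahn, J. (2024). Geodesics in planar Poisson roads random metric. arXiv:2407.07887.

Dauvergne, D. (2025). The 27 geodesic networks in the directed landscape. *Invent. Math.*

Gusfield, D. (1980). *Sensitivity Analysis for Combinatorial Optimization*. Ph.D. thesis, Univ. California, Berkeley.

Gwynne, E. (2021). Geodesic networks in Liouville quantum gravity surfaces. *Probab. Math. Phys.* **2**.

Kahn, J. (2016). Improper Poisson line process as SIRSN in any dimension. *Ann. Probab.* **44** 2694–2725.

Kendall, W. S. (2017). From random lines to metric spaces. *Ann. Probab.* **45** 469–517.

Kesten, H., Sidoravicius, V. and Zhang, Y. (1998). Almost all words are seen in critical site percolation on the triangular lattice. *Electron. J. Probab.* **3**.

Last, G. and Penrose, M. (2018). *Lectures on the Poisson Process*. Cambridge Univ. Press.

Le Gall, J.-F. (2022). Geodesic stars in random geometry. *Ann. Probab.* **50** 1013–1058.

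Miller, J. and Qian, W. (2020). Geodesics in the Brownian map: strong confluence and geometric structure. arXiv:2008.02242.
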